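\documentclass[12pt,leqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\numberwithin{equation}{para}
\newcommand\ZZ{\mathbb Z}
\newcommand\WW{\mathcal W}
\newcommand\eps{\epsilon}
\newcommand\bX{\overline X}
\newcommand\bG{\overline\Gamma}
\newcommand\tS{\widetilde\Sigma}
\newcommand\ncl[1]{\langle\!\langle#1\rangle\!\rangle}
\DeclareMathOperator\diam{diam}

\begin{document}
\title[Finite quotients of cubulated hyperbolic groups]{Small cancellation and orders of elements in finite quotients of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

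\begin{abstract}
In a torsion-free cubulated hyperbolic group, every element outside finitely many conjugacy classes attains every order $m\ge7$ in some finite quotient. This is deduced from an extension of Wise's cubulation theorem for $C'(1/6)$ groups. For $\lambda<1/6$, a $C'(\lambda)$ quotient of any cubulated hyperbolic group is cubulated, provided that the relators are long and not too numerous. No assumption is made on how the relators meet the hyperplanes.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the following notion, taken from Shalen \cite{Sh}.

\begin{definition}
A positive integer $m$ is a \emph{finitistic order} for an element $\gamma$ of a group $\Gamma$ if the image of $\gamma$ in some finite quotient of $\Gamma$ has order exactly $m$.
\end{definition}

\begin{para}
For this to hold, $\gamma$ must have order $m$ in $\Gamma/\ncl{\gamma^m}$, and that group must have enough finite quotients. Hyperbolicity of $\Gamma$ does not supply finite quotients. For example, a torsion-free hyperbolic group that is not residually finite, as announced in \cite{OAI}, has infinitely many conjugacy classes with no finitistic order other than $1$.
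\end{para}

A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Cubulated hyperbolic groups include the cocompact Kleinian groups \cite{BW}, the cocompact arithmetic lattices of simplest type in ${\rm SO}(n,1)$ for every $n$ \cite{BHW,BW}, and the finitely presented $C'(1/6)$ groups \cite{W04}. Here is our main result.

\begin{theorem}\label{main}
Let $\Gamma$ be a torsion-free cubulated hyperbolic group. Consider the pairs $([\gamma],m)$, where $[\gamma]$ is a non-trivial conjugacy class and $m\ge7$ is an integer. For all but finitely many of them, $\Gamma/\ncl{\gamma^m}$ is a cubulated hyperbolic group in which $\gamma$ has order $m$, and $m$ is a finitistic order for $\gamma$.

In particular, every element outside finitely many conjugacy classes has every integer $m\ge7$ as a finitistic order.
\end{theorem}

Shalen \cite{Sh} proved that in a finitely generated torsion-free Kleinian group, each fixed $m>2$ is a finitistic order outside finitely many conjugacy classes. His proof applies the $S$-unit theorem to traces and is specific to ${\rm PSL}_2$. Theorem \ref{main} gives this phenomenon for a far larger class of groups, with one exceptional set for all $m$ and a threshold independent of the group. It does not recover his cases $3\le m\le6$, which we leave open for cubulated groups, or Kleinian groups with rank-$2$ cusps. For $m=2$ the conclusion is false (Proposition \ref{two}).

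Wise's Malnormal Special Quotient Theorem \cite{W21,AGM} gives the conclusion of Theorem \ref{main} when $m$ is a multiple of a number depending on $\gamma$. The omnipotence theorems of \cite{W21,Shep} have the same divisibility restriction. These results therefore do not apply when $m$ is fixed and $\gamma$ varies. We use instead a general theorem on small cancellation quotients.

\begin{para}\label{setup}
Throughout the paper $\Gamma$ is a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$. We assume that no element exchanges the two sides of a hyperplane, as is always the case after a subdivision. Unless otherwise stated, distances, paths and convexity refer to the $1$-skeleton. By \cite{Hag}, an element $g$ of infinite order translates some bi-infinite geodesic, an \emph{axis}, by a positive integer $|g|$ that depends only on $g$. We write $E(g)$ for the maximal virtually cyclic subgroup containing $g$. It is infinite cyclic if $\Gamma$ is torsion-free. For a geodesic $\alpha$ and a set $Y$ of vertices, $\pi_\alpha(Y)$ is the set of all nearest-point projections to $\alpha$ of vertices of $Y$.

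A \emph{system of relators} is a finite set $R$ of elements of infinite order such that the groups $E(r)$, $r\in R$, are infinite cyclic and pairwise non-conjugate, together with an axis $\ell_r$ for a generator of each $E(r)$. The translates $a=g\ell_r$ are called \emph{lines}. We put $r_a=grg^{-1}$ and $|a|=|r|$; these depend only on $a$. The system satisfies $C'(\lambda)$ if
$$\diam\pi_a(a')\le\lambda|a|\qquad\text{for all lines }a\ne a'.$$
For a free group acting on its Cayley tree, this is the usual bound on the lengths of pieces.
\end{para}

\begin{theorem}\label{sc}
There is a constant $c>0$, depending only on the action of $\Gamma$ on $X$, with the following property. Let $0<\lambda<1/6$, and let $L$ be sufficiently large in terms of $\lambda$ and the action. Let $R$ be a system of at most $\exp(L^c)$ relators satisfying $C'(\lambda)$, with $|r|\ge L$ for all $r\in R$. Then $\Gamma/\ncl R$ is hyperbolic and cubulated, and $E(r)\cap\ncl R=\langle r\rangle$ for every $r\in R$.
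\end{theorem}

Hyperbolicity of small cancellation quotients is classical, with smaller constants \cite{Ol,De}; the new assertion is cubulation. For quotients of free groups it is due to Wise \cite{W04}, and for small cancellation over free products to Martin and Steenbock \cite{MS} (see also \cite{JW}). Those theorems need no bound on the number of relators. For general $\Gamma$ the closest result is the criterion of Futer and Wise \cite[Theorem 3.5]{FW}, which rests on Wise's cubical small cancellation theory \cite{W21}. It assumes $C'(1/20)$, and it also requires the overlap of a relator with every \emph{hyperplane} to be small. They verify this for random relators. It can fail completely for particular ones, since a relator may even stabilize a hyperplane.

Our main tool for removing that requirement is Proposition \ref{walls}, which replaces the hyperplanes by new walls adapted to the relators. We select a sparse periodic family of hyperplanes that cuts every line frequently, and we use the boundaries of its complementary regions as walls. The family is chosen at random in a congruence quotient. The new walls resemble the bent hyperplanes that Fioravanti and Hagen \cite{FH} construct, by another method and for another purpose. The estimate that controls them was suggested by multiscale percolation, as in \cite{BC}.

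Section \ref{arith} selects the hyperplanes, Section \ref{prelim} supplies some hyperbolic geometry, and Section \ref{crooked} constructs the walls. Sections \ref{cancel} and \ref{quotient} prove Theorem \ref{sc}, using Wise's idea of joining walls that cross a relator at opposite points. Theorem \ref{main} is deduced in Section \ref{end}.

\section{Hyperplanes and congruence quotients}\label{arith}

\begin{para}
By the \emph{carrier} of a hyperplane we mean the set of endpoints of the edges dual to it. Carriers and halfspaces are convex, and a geodesic crosses each hyperplane at most once. Hyperplane stabilizers are quasiconvex in $\Gamma$.
\end{para}

\begin{para}\label{agol}
We use the following consequences of the theorems of Agol \cite{Ag} and Haglund--Wise \cite{HW}. A cubulated hyperbolic group $G$ embeds in some ${\rm GL}_n(\ZZ)$, and so is residually finite. For every quasiconvex $H\le G$ there is a subgroup $G_1\le G$ of finite index that retracts onto $H\cap G_1$.
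\end{para}

\begin{lemma}\label{linear}
There are a linear action of $\Gamma$ on some $\ZZ^q$ and an equivariant injection of the set of hyperplanes of $X$ into $\ZZ^q$.
\end{lemma}

\begin{proof}
There are finitely many orbits of hyperplanes, and we may take direct sums. So it suffices to realize a hyperplane stabilizer $H$ as the stabilizer of a non-zero integral vector. Regard $\Gamma$ as a subgroup of ${\rm GL}_n(\ZZ)$, and let $\psi:\Gamma_1\to H_1=H\cap\Gamma_1$ be a retraction as in \ref{agol}. Let $\Gamma_1$ act on integral $n\times n$ matrices by $g\cdot A=gA\psi(g)^{-1}$. The identity matrix has stabilizer $H_1$, and so does the corresponding vector $v$ of the module induced to $\Gamma$. The vectors $hv$, for $h\in H/H_1$, lie in distinct summands of the induced module. An element fixing their sum must therefore permute them. Hence their sum has stabilizer $H$.
\end{proof}

\begin{para}\label{constants}
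Write $(x|y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$. Fix an integer $\delta\ge1$ such that
$$(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$$
for all vertices. Fix an integer $b\ge2$ such that every ball of radius $t\ge1$ meets the carriers of at most $b^t$ hyperplanes. Put $\beta=1/(88\delta\log b)$ and $c=\beta/2$. Given $L$, put
$$s=\lfloor\sqrt L\rfloor,\qquad J=\lfloor\beta\log L\rfloor,\qquad K=\delta J,\qquad B=b^{11K}.$$
Then $B^2\le L^{1/4}$. A set of hyperplanes \emph{isolates} an edge $e$ if it contains the hyperplane dual to $e$, and no other hyperplane whose carrier comes within $10K$ of $e$.
\end{para}

\begin{proposition}\label{select}
Let $\eps>0$, and let $L$ be sufficiently large. Let $\mathcal M$ be a $\Gamma$-invariant set of geodesic segments of length $s$, with at most $s\exp(L^c)$ orbits. Then there are an integer $\nu>0$ and a finite $\Gamma$-set $\Omega$, whose elements equivariantly select sets of hyperplanes, such that:
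\begin{enumerate}
\item for each $\omega\in\Omega$, every segment in $\mathcal M$ crosses a selected hyperplane;
\item for each $\omega\in\Omega$, every ball of radius $4K$ meets the carriers of fewer than $2^{J-1}$ selected hyperplanes;
\item every hyperplane is selected by at most $\nu$ elements of $\Omega$, and every edge is isolated by at least $(1-\eps/2)\nu$ elements of $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ denote varying constants that depend only on the action. A \emph{test set} is either the set of $s$ hyperplanes crossing a segment in $\mathcal M$, or the set of at most $B$ hyperplanes whose carriers meet a ball of radius $11K$. There are at most $Cs\exp(L^c)$ orbits of test sets. Each orbit has a representative all of whose carriers come within $2s$ of a fixed vertex. The vectors assigned to these hyperplanes by Lemma \ref{linear} have coordinates of size at most $e^{Cs}$.

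For each pair of distinct hyperplanes in each representative, choose a non-zero coordinate of the difference of their vectors. The product $\Pi$ of these integers satisfies $\log|\Pi|\le CL^2\exp(L^c)$. As in \cite{BR}, Chebyshev's estimate gives a prime $p\le CL^2\exp(L^c)$ not dividing $\Pi$. Let $Q$ be the image of the set of hyperplanes in $(\ZZ/p)^q$. By equivariance, every test set maps injectively to $Q$. Since $\Gamma$ acts on $Q$ through a group of order at most $p^{q^2}$, the test sets have at most $\exp(CL^c)$ distinct images.

Let $\Omega_0$ be the set of all functions $Q\to\{1,\dots,B^2\}$, with the uniform probability measure. A function selects the hyperplanes on whose images it takes the value $1$. Let $\Omega$ consist of the functions that select at least one member of every test set of the first kind, and fewer than $2^{J-1}$ members of every test set of the second kind. Then $\Omega$ is invariant and satisfies (1) and (2). Its complement has probability at most
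$$\exp(CL^c)\left(\exp(-s/B^2)+B^{-2^{J-1}}\right).$$
Here $s/B^2\ge L^{1/4}/2$ and $2^{J-1}\ge L^{\beta\log2}/4$, while $c<\min\{1/4,\beta\log2\}$. So this probability is at most $\eps/(4B^2)$ for large $L$.

Put $\nu=|\Omega_0|/B^2$. A given hyperplane is selected by exactly $\nu$ elements of $\Omega_0$. The hyperplanes relevant to the isolation of an edge lie in one test set of the second kind, so the edge is isolated with probability at least $B^{-2}(1-1/B)$. Assertion (3) follows once $1/B\le\eps/4$.
\end{proof}

\section{Preliminaries on hyperbolic groups}\label{prelim}

\begin{para}
Fix an integer $\theta>2\dim X$ for which the following standard facts hold for all geodesics $\alpha,\alpha'$ in $X$. A path is a $\theta$-local geodesic if its subpaths of length at most $\theta$ are geodesics.
\begin{enumerate}[(H1)]
\item If $d(x,y)\le1$, then $\diam\pi_\alpha(\{x,y\})\le\theta$.
\item If $x'\in\pi_\alpha(x)$, $y'\in\pi_\alpha(y)$ and $d(x',y')>\theta$, then every $\theta$-local geodesic from $x$ to $y$ passes within $\theta$ of each vertex of the segment $[x',y']$ of $\alpha$.
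\item If $d(\pi_\alpha(x),\pi_\alpha(\alpha'))>\theta$, then $\pi_{\alpha'}(x)$ lies in the $\theta$-neighborhood of $\pi_{\alpha'}(\alpha)$.
\item The ends of a $\theta$-local geodesic of length $t$ are at least $t/2$ apart.
\end{enumerate}
Each of these holds for all large $\theta$. Statements (H1), (H2) and (H4) come from thin quadrilaterals and the stability of local geodesics \cite[III.H.1]{BH}. For (H3), apply (H2) and (H1), with a smaller constant, to a shortest path from $x$ to $\alpha'$.
\end{para}

\begin{para}\label{sageev}
The \emph{frontier} of a partition of the vertices of a graph into two non-empty sets is the set of edges joining the two. We use the following form of Sageev's construction (\cite{Sa}; see \cite[Sections 5 and 7]{HrW}). Let a hyperbolic group act properly and cocompactly on a connected, locally finite graph, preserving a set of such partitions. Suppose that each edge lies in finitely many frontiers, that each frontier is quasiconvex, and that the number of partitions separating two vertices tends to infinity with their distance. Then the group is cubulated.
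\end{para}

The next result is the source of the number $7$. What matters is that the coefficient of $|h|$ is $1$.

\begin{proposition}\label{overlap}
Suppose that $\Gamma$ is torsion-free. There is a constant $C_0$ such that if $h$ generates a maximal infinite cyclic subgroup, $\ell$ is an axis of $h$, and $g\notin\langle h\rangle$, then $\diam\pi_\ell(g\ell)\le|h|+C_0$.
\end{proposition}

\begin{proof}
Suppose that $\diam\pi_\ell(g\ell)-|h|\to\infty$ along a sequence of examples, whose index we suppress. By (H2), a segment of $\ell$ whose length exceeds $|h|$ by an amount tending to infinity lies within $\theta$ of $g\ell$.

For the rest of this proof, $d$ is the CAT(0) metric. It is hyperbolic, and its axes lie uniformly close to the combinatorial ones. So for a suitable choice of $h'=gh^{\pm1}g^{-1}$ there are unit-speed axes $A,A'$, which $h,h'$ translate forward by the same amount $\tau$, such that
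$$d(A(t),A'(t))\le C_1\qquad(0\le t\le\tau+M).$$
Here $C_1$ is fixed and $M\to\infty$. Since $g\notin E(h)$, we have $h^k\ne h'^k$ for all $k\ne0$. The elements $h^{-k}h'^k$ with $0\le k\le M/\tau$ are therefore distinct, and they move $A(0)$ by at most $2C_1$. Hence $M/\tau$ is bounded and $\tau\to\infty$. Decreasing $M$, we may assume $M\le\tau$.

Put $u=h^{-1}h'$, $x=A(0)$ and $y=A(M)$. The element $u$ has infinite order, and it moves $x$ and $y$ by at most $2C_1$. If $x_1,x_2$ stay at bounded distance from $x$, and $y_1,y_2$ from $y$, the CAT(0) quadrilateral inequality gives
$$\left|d(x_1,y_1)^2+d(x_2,y_2)^2-d(x_1,y_2)^2-d(x_2,y_1)^2\right|\le d(x_1,x_2)^2+d(y_1,y_2)^2.$$
The four distances on the left are $M+O(1)$, so
$$d(x_1,y_1)-d(x_1,y_2)=d(x_2,y_1)-d(x_2,y_2)+o(1).$$
(This is the strong bolicity of CAT(0) spaces; compare \cite{BK}.) It follows that, for fixed $k\in\ZZ$, the quantity
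$$\phi(k)=d(x,u^ky)-d(x,y)=d(u^{-k}x,y)-d(x,y)$$
changes by $o(1)$ when $x$ or $y$ is moved a bounded distance. Thus
$$\phi(k+1)-\phi(k)=d(u^{-k}x,uy)-d(u^{-k}x,y)=\phi(1)+o(1),$$
and $\phi(k)=k\phi(1)+o(1)$. Now
$$\tau\le d(y,h'y)\le d(y,hx)+d(hx,huy)=\tau-M+d(x,uy),$$
so $\phi(1)\ge0$. The same argument with $h$ and $h'$ exchanged, using $A'(0)$ and $A'(M)$, gives $\phi(-1)\ge-o(1)$. Hence $\phi(k)=o(1)$ for each fixed $k$.

Let $z=A(M/2)$. By thinness of triangles, $z$ and $u^kz$ eventually lie within $C_2$ of the geodesic $[x,u^ky]$, where $C_2$ does not depend on $k$. This geodesic has length $M+o(1)$, and $d(x,z)=d(u^kz,u^ky)=M/2$. So $d(z,u^kz)\le4C_2+o(1)$. Thus arbitrarily many elements of $\Gamma$ move a point by at most $4C_2+1$, which is impossible for a proper cocompact action.
\end{proof}

\section{Walls adapted to the relators}\label{crooked}

\begin{para}
In Sections \ref{crooked}--\ref{quotient}, $R$ is a non-empty system as in Theorem \ref{sc}, with $c$ as in \ref{constants}. Define $\eps>0$ by
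$$\lambda=\tfrac16-20\eps.$$
We always take $L$ large in terms of $\eps$ and the action. In particular $K>\theta$, and constants depending only on $\theta$ are negligible compared with $\eps L$. Recall that $|a|\ge L$ for every line $a$.
\end{para}

Given $\omega\in\Omega$ as in Proposition \ref{select}, call a halfspace \emph{selected} if its hyperplane is. A family of sets is \emph{connected} if its intersection graph is connected.

\begin{lemma}\label{cluster}
Let $p$ be a vertex and $t\ge1$ an integer. If $x$ and $y$ lie in the union of a connected family of selected halfspaces, each at distance at least $t$ from $p$, then $(x|y)_p\ge t-K$.
\end{lemma}

\begin{proof}
It suffices to treat the connected subfamilies of one finite family. For these we use downward induction on $t$; the statement is vacuous for large $t$.

Call a member of the family \emph{near} if its distance from $p$ is less than $t+K$, and \emph{far} otherwise. A \emph{block} is either a near halfspace, or the union of a connected component of the family of far ones. Any two vertices $z,z'$ of a block satisfy $(z|z')_p\ge t$. For far blocks this is the induction hypothesis. For a halfspace it holds because $(z|z')_p$ is the distance from $p$ to the median of $p,z,z'$, and the median lies in the halfspace.

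Take a shortest sequence of blocks leading from $x$ to $y$ in which consecutive blocks meet. Applying the hyperbolicity inequality $J$ times shows that $(z|z')_p\ge t-\delta J=t-K$ for all $z,z'$ in the first $2^J$ blocks. So it suffices to show that there are fewer than $2^J$ blocks.

Suppose not. No two far blocks are consecutive, so the first $2^J$ blocks include at least $2^{J-1}$ near halfspaces. None contains $p$, so their hyperplanes are distinct. In each one take a vertex closest to $p$; it belongs to the carrier. Any two of these vertices $z,z'$ satisfy
$$d(z,z')\le2(t+K)-2(t-K)=4K.$$
This contradicts Proposition \ref{select}(2).
\end{proof}

\begin{proposition}\label{walls}
There is a $\Gamma$-set $\WW$ of \emph{walls}, with vertex sets $C_w$ and connected subgraphs $Z_w$ of $X$ assigned equivariantly to $w\in\WW$, as follows. The set $\partial w$ of edges with exactly one end in $C_w$ is non-empty and lies in $Z_w$. For some positive integers $\kappa$ and $\rho\le\eps L/4$:
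\begin{enumerate}[(W1)]
\item each edge lies in $\partial w$ for at most $\kappa$ walls $w$, and a geodesic contains at most two edges of any $\partial w$;
\item the sets $\partial w$ are uniformly quasiconvex;
\item $\diam\pi_a(Z_w)\le\eps|a|$ for every wall $w$ and every line $a$;
\item if $\sigma$ is a segment of length $|\sigma|\ge\rho$ in a geodesic $\alpha$, then at least $(1-\eps)\kappa|\sigma|$ walls are transverse to $\alpha$ at an edge of $\sigma$.
\end{enumerate}
Here $w$ is \emph{transverse to $\alpha$ at $e$} if $e$ is the only edge of $\alpha$ in $\partial w$, and $\pi_\alpha(\partial w)$ lies within $\rho$ of $e$. Moreover, the walls come in pairs with identical sets $C_w$.
\end{proposition}

\begin{proof}
On each $\ell_r$ mark the $s$ segments of length $s$ that begin at the positions $\lfloor i|r|/s\rfloor$, $0\le i<s$. They have no common edges, since $|r|\ge s^2$. Apply Proposition \ref{select} to the set of all their translates. For large $L$, any segment of a line $a$ of length at least $\eps|a|/2$ contains more than $2\theta$ edge-disjoint marked segments. It therefore crosses more than $2\theta$ selected hyperplanes, for every $\omega\in\Omega$.

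Fix $\omega$. A \emph{cell} is a maximal set of vertices no two of which are separated by a selected hyperplane. Cells are convex. The complement of a cell $U$ is the union of the selected halfspaces disjoint from $U$. A \emph{cluster} of $U$ is the union of a connected component of this family of halfspaces. Every edge leaving a cluster ends in $U$. Indeed, two disjoint halfspaces joined by an edge are complementary, so they cannot both miss $U$.

Let $\WW$ consist of two copies of each triple $w=(\omega,U,C)$, where $U$ is a cell for $\omega$ and $C$ is a cluster of $U$. Put $C_w=C$, and let $Z_w$ be the subgraph spanned by $U$ together with $\partial w$. Put $\kappa=4\nu$ and $\rho=8K$.

\emph{Proof of (W1).} For a given $\omega$, an edge lies in $\partial w$ for exactly four walls if its hyperplane is selected, and for none otherwise. A geodesic meets the convex set $U$ in an interval, so at most two of its edges have exactly one end in $U$.

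\emph{Proof of (W2).} Take two edges of $\partial w$, with ends $z,z'$ in $C$. Let $p$ lie on a geodesic between their ends in $U$. Then $p\in U$ and $(z|z')_p\le2$, so Lemma \ref{cluster} gives $d(p,C)\le K+2$. A shortest path from $p$ to $C$ contains an edge of $\partial w$.

\emph{Proof of (W3).} Otherwise (H1) gives $\diam\pi_a(U)\ge\eps|a|/2$. By (H2) and convexity, $U$ comes within $\theta$ of both ends of a segment of $a$ of length at least $\eps|a|/2$. No selected hyperplane separates vertices of $U$, so at most $2\theta$ of them cross this segment. This contradicts the first paragraph.

\emph{Proof of (W4).} For an edge $e$ of $\alpha$, let $N_e$ be the carrier of its hyperplane. Call $e$ \emph{steep} if every vertex of $\alpha$ at distance $7K$ from $e$ is more than $2K$ from $N_e$.

If $e$ is not steep, some vertex of $N_e$ projects to $\alpha$ at distance at least $3K$ from $e$. By (H2) and convexity, $N_e$ then comes within $\theta$ of each vertex in the first $3K$ steps of $\alpha$ on that side of $e$. So in a segment of length at most $2K$, each non-steep edge has its carrier within $\theta$ of an end of the segment, and there are at most $2b^\theta$ such edges. Cutting $\sigma$ into segments of lengths between $K$ and $2K$, we see that at least $(1-\eps/2)|\sigma|$ of its edges are steep, for large $L$.

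By Proposition \ref{select}(3), it now suffices to prove the following: if $e$ is steep, $\omega$ isolates $e$, and $w=(\omega,U,C)$ has $e\in\partial w$, then $w$ is transverse to $\alpha$ at $e$. Let $u\in U$ and $v\in C$ be the ends of $e$. Suppose that some edge of $\partial w$, with ends $z_U\in U$ and $z_C\in C$, has a projection more than $8K$ from $e$. Then both ends project more than $7K$ from $e$, on the same side. Let $p$ be the vertex of $\alpha$ on that side at distance $7K$ from $e$.

If $p$ is on the side of $v$, the hyperplane of $e$ separates $p$ from $U$. By (H2), a geodesic $[u,z_U]\subset U$ passes within $\theta$ of $p$. So $d(p,N_e)\le\theta$, contrary to steepness.

If $p$ is on the side of $u$, then $p\in U$ by isolation. By isolation and steepness, every selected carrier is more than $2K$ from $p$. Lemma \ref{cluster} gives $(v|z_C)_p\ge K>\theta$. But by (H2) a geodesic $[v,z_C]$ passes within $\theta$ of $p$, which is a contradiction.

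Hence $\pi_\alpha(\partial w)$ lies within $8K$ of $e$. By isolation, $e$ is then the only edge of $\alpha$ in $\partial w$.
\end{proof}

\section{Small cancellation}\label{cancel}

Put $N=\ncl R$ and $\bG=\Gamma/N$, and let $\bX$ be the quotient of the $1$-skeleton of $X$ by $N$. The group $\bG$ acts properly and cocompactly on $\bX$. The following proposition takes the place of Greendlinger's lemma. Its proof grows curves until they collide, somewhat as in the rectified diagrams of \cite{W21}.

\begin{proposition}\label{green}
Let $\alpha$ be a path in $X$ from $x$ to $y$ such that $\diam\pi_a(\alpha)\le(\frac12+\eps)|a|$ for every line $a$. Let $S$ be a non-empty subset of $N$. Suppose that for each $n\in S$ there is a path $P_n$ from $x$ to $ny$ such that every line $a$ satisfies
$$\diam\pi_a(P_n)\le(2\lambda+2\eps)|a|\qquad\text{or}\qquad\langle r_a\rangle n\subset S.$$
Then $1\in S$.
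\end{proposition}

\begin{proof}
The \emph{area} of $n\in N$ is the least number of factors in an expression of $n$ as a product of elements $r_a^j$, where $a$ is a line and $j\ne0$. Choose $n\in S$ of least area $A$, and suppose that $A\ge1$.

\emph{Step 1: a planar surface.} Let $\Sigma$ be a disk with $A$ holes. The expression for $n$ defines a homomorphism $\pi_1(\Sigma)\to\Gamma$ taking the outer boundary to $n$ and the boundaries of the holes to the factors. Divide the outer boundary into a $P$-arc and an $\alpha$-arc. The lifts to the universal cover $\tS$ of these two arcs will be called \emph{outer sides}, and the lifts of the boundaries of the holes \emph{inner sides}.

Since $X$ is contractible, there is an equivariant map $\tS\to X$ that takes each inner side homeomorphically onto a line, and one lift of the outer boundary onto the path
$$\cdots P_n\cdot(n\alpha)^{-1}\cdot nP_n\cdot(n^2\alpha)^{-1}\cdots.$$
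Triangulate $\Sigma$ finely and move the images of the vertices to nearby vertices of $X$. This gives an equivariant map $f$ on vertices under which each triangle has image of diameter at most $\theta$. We may arrange that each side $u$ traces its path $f(u)$ once, possibly with pauses.

\emph{Step 2: strips.} A wall $w$ \emph{cuts} an edge of $\tS$ if exactly one end maps into $C_w$. It cuts zero or two edges of each triangle. So a boundary edge cut by $w$ begins a \emph{strip} of triangles, in which consecutive triangles share an edge cut by $w$. By (W1) there are finitely many $\pi_1(\Sigma)$-orbits of pairs consisting of an edge and a wall cutting it. These orbits are the vertices of a finite graph of valence at most $2$, whose edges come from triangles. A strip corresponds to a component with a vertex of valence $1$. Hence it is finite, and it ends at another boundary edge.

Assign some of the triangles of $\tS$ to inner sides, equivariantly and each to at most one side, subject to the following rule. A triangle assigned to $u$ must lie on a strip beginning on $u$, all of whose earlier triangles are also assigned to $u$. Choose a maximal such assignment.

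Let $u$ be an inner side, $a=f(u)$, and $z$ a vertex of $a$. By (W4) some wall $w$ is transverse to $a$ at an edge within $\rho$ of $z$. Follow its strip from $u$. If all its triangles are assigned to $u$, let $u'$ be the side where it ends. Then $u'\ne u$ by transversality, and $Z_w$ meets $f(u')$. Otherwise consider its first triangle not assigned to $u$. By maximality this triangle is assigned to an inner side $u'\ne u$. Then $Z_w$ comes within $3\theta$ of some $Z_{w'}$ that meets $f(u')$. In either case call $u'$ a \emph{neighbor} of $u$. By (W3) and (H1),
\begin{equation}\label{cover}
d\bigl(z,\pi_a(f(u'))\bigr)\le\rho+2\eps|a|+3\theta^2\le3\eps|a|.
\end{equation}

\emph{Step 3: an ideal triangulation.} Consider the dual graph of the triangulation, including edges that run to the midpoints of boundary edges. Choose in it, equivariantly, a forest joining the triangles assigned to each inner side $u$ to that side. We require each tree to use only triangles assigned to $u$ and to meet $u$ once. Each side $u$, with its forest, is joined to each neighbor, with its forest, by a single edge of the dual graph.

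In $\Sigma$, collapse the boundary of each hole, together with its forest, to a point. Slide the ends of dual edges on each outer arc to one point of that arc. We obtain a disk with $A$ interior vertices, and two boundary vertices $v_P$ and $v_\alpha$. The edges joining neighbors become arcs with disjoint interiors. They are essential, since their lifts join distinct sides. Keep one in each homotopy class, and extend this collection to an ideal triangulation $\mathcal T$ of the disk with these $A+2$ vertices. Loops, multiple edges and self-folded triangles are allowed. Every inner side is joined to each of its neighbors by a lift of an edge of $\mathcal T$.

Suppose that a lifted edge of $\mathcal T$, not a lift of a loop, joins an inner side $u$ to a side $u'$. Put $a=f(u)$. We claim that
\begin{equation}\label{three}
\frac{\diam\pi_a(f(u'))}{|a|}\le
\begin{cases}\lambda&\text{if $u'$ is an inner side},\\
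2\lambda+2\eps&\text{if $u'$ lies over $v_P$},\\
\frac12+\eps&\text{if $u'$ lies over $v_\alpha$}.\end{cases}
\end{equation}
The last case is a hypothesis. In the first case it suffices to see that $f(u')\ne a$. If $f(u')=a$, a simple closed curve surrounding the edge and its two holes would represent a power of $r_a$, and $n$ would have area less than $A$. In the second case, translate so that $u'$ is the side originally mapped to $P_n$. Cutting along the edge gives $n=r_a^jn'$, where $n'$ has area less than $A$. So $n'\notin S$, and the first alternative in the hypothesis must hold for $a$.

\emph{Step 4: counting.} If $\mathcal T$ has no loops, let $\Delta$ be the whole disk. Otherwise let $\Delta$ be the disk bounded by an innermost loop. It has $A'\ge1$ interior vertices and $k\in\{1,2\}$ boundary vertices, and hence $3A'+k-3$ interior edges. None of these edges is a loop.

For an interior vertex $v$ of $\Delta$, let $e_P$ and $e_\alpha$ be the numbers of edges from $v$ to $v_P$ and to $v_\alpha$, and let $i$ be the number of other edges at $v$. Put $\chi(v)=6-i-2e_P-2e_\alpha$. Each interior edge contributes at most $2$ to $\sum_v(i+2e_P+2e_\alpha)$, so
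\begin{equation}\label{euler}
\sum_v\chi(v)\ge6A'-2(3A'+k-3)\ge2.
\end{equation}

Let $u$ be an inner side over $v$, and $a=f(u)$. Modulo the stabilizer of $u$, the line $a$ has at least $|a|$ vertices. By \eqref{cover} they are covered by sets, one for each edge at $v$, of cardinality at most $\diam\pi_a(f(u'))+7\eps|a|$. With \eqref{three} this gives
$$1\le(i+2e_P)(\tfrac16-13\eps)+e_\alpha(\tfrac12+8\eps).$$
Suppose that $\chi(v)>0$. If $e_\alpha=0$ then $i+2e_P\le5$, and if $e_\alpha=1$ then $i+2e_P\le3$. Both contradict the last inequality. So $e_\alpha=2$, $e_P=0$ and $i\le1$. Then $\chi(v)=2-i$ is the number of corners at $v$ lying between two edges that run to $v_\alpha$. In the triangle at such a corner, the opposite edge is a loop. The only possible loop in $\Delta$ is its boundary, so $\Delta$ has at most one such corner. Hence $\sum_v\chi(v)\le1$, contrary to \eqref{euler}.
\end{proof}

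\begin{lemma}\label{half}
Put $\Lambda=2\max_{r\in R}|r|+4\theta$. If a finite path $\alpha$ in $X$ projects to a $\Lambda$-local geodesic in $\bX$, then $\diam\pi_a(\alpha)\le(\frac12+\eps)|a|$ for every line $a$.
\end{lemma}

\begin{proof}
The path $\alpha$ is itself a $\Lambda$-local geodesic. If the conclusion fails, then by (H2) it passes within $\theta$ of vertices $p,q\in a$ with $(\frac12+\eps)|a|<d(p,q)\le|a|$. By (H4) the subpath between these two visits has length at most $\Lambda$. So it projects to a geodesic, of length more than $(\frac12+\eps)|a|-2\theta$. But the images of $p$ and $q$ in $\bX$ are less than $(\frac12-\eps)|a|$ apart. This is impossible, since $\eps|a|\ge2\theta$.
\end{proof}

\begin{corollary}\label{hyp}
The group $\bG$ is hyperbolic, and $E(r)\cap N=\langle r\rangle$ for each $r\in R$.
\end{corollary}

\begin{proof}
Lift a closed path in $\bX$ that is a $\Lambda$-local geodesic to a path $\alpha$ from $x$ to $y$, and choose $n\in N$ with $ny=x$. Proposition \ref{green}, with $S=\{n\}$ and $P_n$ constant, gives $n=1$. By (H4), $\alpha$ has length $0$. So every non-constant closed path in $\bX$ can be shortened by replacing a subpath of length at most $\Lambda$. This gives a linear isoperimetric inequality, and $\bX$ is hyperbolic \cite[III.H.2]{BH}.

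Now let $h\in E(r)\cap N$ and $x\in\ell_r$. Take $\alpha$ constant at $x$, take $S=\langle r\rangle h$, and let $P_n$ be the segment of $\ell_r$ from $x$ to $nx$. The second alternative of Proposition \ref{green} holds for $a=\ell_r$, and the first holds for all other lines. Hence $h\in\langle r\rangle$.
\end{proof}

\section{Cubulating the quotient}\label{quotient}

\begin{para}\label{opposite}
For a line $a$, let $\WW(a)$ be the set of walls $w$ such that $\partial w$ contains exactly one edge of $a$. Order $\WW(a)$ by the position of this edge, in the direction of $r_a$. The stabilizer of $a$ acts freely on its edges, so ties can be broken $\Gamma$-equivariantly. Number the walls of $\WW(a)$ consecutively by the integers. Since walls come in pairs, $r_a$ shifts the numbering by an even integer $2t$, and (W4) gives $2t\ge(1-\eps)\kappa|a|$.

Two walls of $\WW(a)$ are \emph{opposite along $a$} if their numbers differ by an odd multiple of $t$. The walls opposite to a given one form a single $\langle r_a\rangle$-orbit. By (W1), opposite walls cross $a$ in edges whose distance is at least
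$$t/\kappa-2\ge(\tfrac12-\eps)|a|.$$
A \emph{chain} is a sequence $w_0,a_1,w_1,\dots,a_k,w_k$, with $k\ge0$, in which $w_{i-1}$ and $w_i$ are opposite along $a_i$. It is \emph{reduced} if $a_i\ne a_{i+1}$ for all $i$. Its \emph{support} is the connected graph $Z=Z_{w_0}\cup a_1\cup\dots\cup a_k\cup Z_{w_k}$. Let $Z_i^-$ and $Z_i^+$ be the unions of the terms before and after $a_i$ in this expression.
\end{para}

\begin{lemma}\label{chain}
For a reduced chain:
\begin{enumerate}
\item the sets $\pi_{a_i}(Z_i^-)$ and $\pi_{a_i}(Z_i^+)$ have diameter at most $(\lambda+2\eps)|a_i|$, and they are at least $|a_i|/6$ apart;
\item $\diam\pi_a(Z)\le(2\lambda+2\eps)|a|$ for every line $a$ other than $a_1,\dots,a_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We bound the diameter of $\pi_{a_i}(Z_i^-)$ by induction on $i$. The case $i=1$ follows from (W3). Assume the bound for some $i<k$. The set $\pi_{a_i}(Z_{w_i}\cup a_{i+1})$ has diameter at most $(\lambda+\eps)|a_i|$ and contains the edge where $w_i$ crosses $a_i$. The set $\pi_{a_i}(Z_i^-)$ contains the edge where $w_{i-1}$ crosses. So these two sets are at least $(\frac12-2\lambda-4\eps)|a_i|>\theta$ apart. By (H3), $\pi_{a_{i+1}}(Z_i^-)$ lies within $\theta$ of $\pi_{a_{i+1}}(a_i)$. Since $Z_{i+1}^-=Z_i^-\cup a_i\cup Z_{w_i}$, we obtain
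$$\diam\pi_{a_{i+1}}(Z_{i+1}^-)\le(\lambda+\eps)|a_{i+1}|+2\theta\le(\lambda+2\eps)|a_{i+1}|.$$
The bound for $Z_i^+$ is symmetric. The two projections are then at least $(\frac12-2\lambda-5\eps)|a_i|>|a_i|/6$ apart. This proves (1).

For (2), note that $|a_i|/6>\lambda|a_i|+2\theta$. So for each $i$ the set $\pi_{a_i}(a)$ is more than $\theta$ from at least one of the sets $\pi_{a_i}(Z_i^\pm)$. For that sign, (H3) places $\pi_a(Z_i^\pm)$ within $\theta$ of $\pi_a(a_i)$. Let $i$ be the largest index for which the minus sign works, or $i=0$ if there is none. If $i<k$, the plus sign works for $i+1$. Hence $\pi_a(Z)$ lies within $\theta$ of $\pi_a(a_i\cup Z_{w_i}\cup a_{i+1})$, where undefined terms are omitted. This last set has diameter at most $(2\lambda+\eps)|a|$.
\end{proof}

Call walls $w$ and $w'$ \emph{equivalent} if there is a chain from $w$ to $nw'$ for some $n\in N$. This is a $\Gamma$-invariant equivalence relation, and $N$ preserves each class.

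\begin{lemma}\label{lift}
Let $w$ and $w'$ be equivalent. Suppose that some path $\alpha$ from $x\in Z_w$ to $y\in Z_{w'}$ projects to a geodesic in $\bX$. Then there is a reduced chain from $w$ to $w'$ itself.
\end{lemma}

\begin{proof}
Let $S$ be the set of $n\in N$ for which there is a reduced chain from $w$ to $nw'$. A shortest chain from $w$ to a wall of $Nw'$ is reduced. Indeed, if $a_i=a_{i+1}$, then a power of $r_{a_i}$ carries $w_{i+1}$ to $w_{i-1}$, and applying it to the tail of the chain gives a shorter one. So $S\ne\emptyset$.

For $n\in S$, choose a reduced chain from $w$ to $nw'$, and a path $P_n$ from $x$ to $ny$ in its support. For lines not in the chain, Lemma \ref{chain}(2) gives the first alternative of Proposition \ref{green}. If $a=a_i$, applying $r_a^j$ to $w_i,a_{i+1},\dots,w_k$ gives a reduced chain from $w$ to $r_a^jnw'$, so the second alternative holds. By Lemma \ref{half} the proposition applies, and $1\in S$.
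\end{proof}

\begin{proposition}\label{cub}
The group $\bG$ is cubulated.
\end{proposition}

\begin{proof}
We verify the conditions of \ref{sageev} for the action on $\bX$.

\emph{Step 1: the partitions.} Let $\mathfrak c$ be an equivalence class of walls. Let $F(x,y)\in\ZZ/2$ count the walls $w\in\mathfrak c$ for which $C_w$ contains exactly one of $x$ and $y$. There are finitely many, by (W1). The function $F$ is $N$-invariant, and $F(x,z)=F(x,y)+F(y,z)$. Hence $n\mapsto F(x,nx)$ is a homomorphism on $N$ that does not depend on $x$.

For $x$ on a line $a$, the value $F(x,r_ax)$ counts the $\langle r_a\rangle$-orbits of pairs $(w,e)$, where $w\in\mathfrak c$ and $e$ is an edge of $a$ in $\partial w$. An orbit of walls crossing $a$ twice contributes two. The orbits of walls crossing $a$ once come in opposite pairs. So the homomorphism vanishes, and $F$ descends to $\bX$. Unless $F=0$, it partitions the vertices of $\bX$ into two non-empty sets. These partitions form a $\bG$-invariant set, and each edge lies in at most $\kappa$ frontiers.

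\emph{Step 2: quasiconvexity.} Let $V$ be the image in $\bX$ of $\bigcup_{w\in\mathfrak c}\partial w$. A geodesic between vertices of $V$ lifts to a geodesic $\alpha$ from $\partial w$ to $\partial w'$, with $w,w'\in\mathfrak c$. Take a reduced chain from $w$ to $w'$, by Lemma \ref{lift}. By Lemma \ref{chain}(1) and (H2), $\alpha$ passes within $\theta$ of every $a_i$. So $\alpha$ is covered by segments each of which has both ends within $\theta$ of one set $a_i\cup\partial w_i\cup a_{i+1}$ (undefined terms being omitted). These sets are uniformly quasiconvex by (W2). The image of $a_i$ in $\bX$ meets $V$ and has diameter at most $\Lambda$. Hence $V$ is quasiconvex.

There are finitely many $\Gamma$-orbits of pairs $(w,e)$ with $e\in\partial w$. So the stabilizer of $\mathfrak c$ acts cocompactly on $V$. The frontier of the partition is a non-empty invariant subset of $V$. It is therefore at finite Hausdorff distance from $V$, and is quasiconvex.

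\emph{Step 3: unobstructed vertices.} Let $\alpha$ be a lift of a finite geodesic of $\bX$ of length at least $\rho$. For a line $a$, let $I_a$ be the smallest segment of $\alpha$ containing $\pi_\alpha(a)$. If $|I_a|>\theta$, then $I_a$ lies within $\theta$ of $a$ by (H2). So Lemma \ref{half} and $C'(\lambda)$ give
\begin{equation}\label{shadows}
|I_a|\le(\tfrac12+2\eps)|a|,\qquad|I_a\cap I_{a'}|\le(\lambda+\eps)\min\{|a|,|a'|\}\quad(a\ne a').
\end{equation}
Say that $a$ \emph{obstructs} a vertex $p$ of $\alpha$ if $I_a$ contains both a vertex within $\eps L$ of $p$ and a vertex at distance at least $(\frac13+10\eps)|a|$ from $p$.

Suppose that $a$ obstructs $p$, and let $p'$ be a vertex nearest the midpoint of $I_a$. On each side of $p'$, the segment $I_a$ extends at least $(\frac16+4\eps)|a|$ and at most $(\frac14+2\eps)|a|$. So $a$ does not obstruct $p'$. If another line $a'$ did, then $I_a\cap I_{a'}$ would have length at least $\frac16\min\{|a|,|a'|\}$, contrary to \eqref{shadows}. Thus every vertex of $\alpha$ is within $\Lambda$ of an unobstructed vertex.

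\emph{Step 4: separation.} Let $p$ be unobstructed. By (W4), some wall $w$ is transverse to $\alpha$ at an edge $e$ whose ends are both within $\rho$ of $p$. We claim that if $w'\ne w$ is equivalent to $w$, then $\partial w'$ contains no edge of $\alpha$.

Suppose it does. Let $y$ be an end of that edge and $x$ an end of $e$. Lemma \ref{lift} gives a reduced chain from $w$ to $w'$, with $k\ge1$. Put $a=a_1$. Since $a$ meets $\partial w$, transversality shows that $I_a$ has a vertex within $2\rho\le\eps L$ of $p$. Choose $x'\in\pi_a(x)$ and $y'\in\pi_a(y)$. By \ref{opposite}, (W3) and Lemma \ref{chain}(1),
$$d(x',y')\ge\bigl(\tfrac12-\eps-\eps-(\lambda+2\eps)\bigr)|a|=(\tfrac13+16\eps)|a|.$$
By (H2), $\alpha$ passes within $\theta$ of $y'$, so $I_a$ has a vertex $y''$ within $\theta$ of $y'$. Also by (H2), a geodesic $[x,y']$ passes within $\theta$ of $x'$, so $d(x,y')\ge d(x',y')-\theta$. Hence
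$$d(p,y'')\ge d(x',y')-2\theta-\rho\ge(\tfrac13+10\eps)|a|.$$
So $a$ obstructs $p$, a contradiction. This proves the claim.

The class of $w$ therefore defines a partition whose frontier meets the image of $\alpha$ exactly in the image of $e$. This partition separates the ends of the geodesic, and different edges $e$ give different partitions. Every vertex of $\alpha$ is within $\Lambda+\rho$ of such an edge. So the number of partitions separating two vertices of $\bX$ grows at least linearly with their distance. Since $\bG$ is hyperbolic, \ref{sageev} applies.
\end{proof}

Corollary \ref{hyp} and Proposition \ref{cub} together prove Theorem \ref{sc}.

\section{Proof of the main theorem}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $X$ as in \ref{setup}. Let $L$ be large enough for Theorem \ref{sc} with $\lambda=2/13$, and at least $91C_0$, where $C_0$ comes from Proposition \ref{overlap}. There are finitely many conjugacy classes of any given translation length. So all but finitely many of the pairs $([\gamma],m)$ satisfy $m|\gamma|\ge L$.

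Take such a pair, let $h$ generate $E(\gamma)$, and put $r=\gamma^m$ and $R=\{r\}$. Then $|r|\ge L$ and $|r|\ge7|h|$. By Proposition \ref{overlap}, distinct lines satisfy
$$\diam\pi_a(a')\le|h|+C_0\le\left(\tfrac17+\tfrac1{91}\right)|r|=\tfrac2{13}|r|.$$
By Theorem \ref{sc}, the group $\Gamma/\ncl{\gamma^m}$ is hyperbolic and cubulated, and $\gamma$ has order $m$ in it. This group is residually finite by \ref{agol}. So it has a finite quotient in which $\gamma,\dots,\gamma^{m-1}$ all survive, and there $\gamma$ has order $m$.
\end{proof}

Under a hypothesis on overlaps, many orders can be prescribed at once, including small ones.

\begin{corollary}
Let $0<\mu<1/3$, and let $L$ be sufficiently large. Let $\gamma_1,\dots,\gamma_k$ be a system of relators satisfying $C'(\mu)$, with $|\gamma_i|\ge L$ and $k\le\exp(L^c)$. Then for any integers $m_1,\dots,m_k\ge2$ there is a finite quotient of $\Gamma$ in which each $\gamma_i$ has order $m_i$.
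\end{corollary}

\begin{proof}
The system $\{\gamma_i^{m_i}\}$ satisfies $C'(\mu/2)$. Apply Theorem \ref{sc} and residual finiteness.
\end{proof}

Finally, Theorem \ref{main} does need a lower bound on $m$.

\begin{proposition}\label{two}
There is a torsion-free cubulated hyperbolic group $\Gamma$ with infinitely many conjugacy classes $[\gamma]$ such that $\Gamma/\ncl{\gamma^2}$ is trivial. None of these has $2$ as a finitistic order.
\end{proposition}

\begin{proof}
Put $W_k(u,v)=\prod_{i=1}^{100}u^{k+2i}v^{k+2i+1}$, write $x'=y^{-1}xy$, and let
$$\Gamma=\langle\,x,y\mid W_{1000}(x,x'),\ \ W_{1000}(x',x)\,x,\ \ W_{2000}(x,x')\,y\,\rangle.$$
Each word $y^{\pm1}x^ey^{\pm1}$ with $e\ne0$ occurs at most once in the three cyclic relators and their inverses. So no relator is a proper power, and pieces have length at most $2\cdot2201+2$. The relators have length more than $200000$. The presentation therefore satisfies the classical $C'(1/6)$ condition. Hence $\Gamma$ is torsion-free and hyperbolic, $x\ne1$, and $\Gamma$ is cubulated by \cite{W04}.

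If $y$ belonged to $E(x)$, then $x'=x$, and the first relator would give $x$ finite order. So $y\notin E(x)$, and $y$ carries neither end of an axis of $x$ to an end of that axis. Consequently the translation lengths of the elements $\gamma_n=x^ny$ tend to infinity, and these elements lie in infinitely many conjugacy classes.

We have $\gamma_n^{-1}x\gamma_n=x'$. So in $\Gamma/\ncl{\gamma_n^2}$, conjugation by $\gamma_n$ exchanges $x$ and $x'$. The first relator then gives $W_{1000}(x',x)=1$, the second gives $x=1$, and the third gives $y=1$.
\end{proof}

\end{document}
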